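\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\YM}{\operatorname{YM}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\X}{\mathcal X}

\title[Generic singularities of Yang--Mills minimizers]
{Generic singularities of Yang--Mills minimizers in dimension five are instanton cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for an open dense set of smooth boundary connections the $SU(2)$
Yang--Mills Plateau problem on the $5$-ball has a unique minimizer, and that each of
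its finitely many singularities is asymptotic to the cone over a self-dual or
anti-self-dual instanton. In particular, for such data every singularity has
nonzero second Chern number. The proof includes existence, compactness and
regularity up to the boundary for all smooth data.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The result}
Let $B$ be the open unit ball of $\R^5$, let $P\to S^4=\partial B$ be an
$SU(2)$-bundle, and let $\mathcal A(P)$ be the space of smooth connections on $P$,
with the $C^\infty$-topology. For $\phi\in\mathcal A(P)$ we denote by
$\mathcal R_\phi$ the class of smooth finite-energy connections $A$, defined on some
$SU(2)$-bundle over $\bar B$ minus a finite subset of $B$, which pull back to $\phi$
on $S^4$. The identification of the boundary bundle with $P$ is part of the data, and
connections related by an isomorphism preserving it are considered equal. We study
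the problem
\begin{equation}\label{plateau}
 W(\phi):=\inf\Big\{\YM(A):=\int_B|F_A|^2:\ A\in\mathcal R_\phi\Big\}.
\end{equation}
Here $|F|^2=-\sum_{i<j}\tr F_{ij}^2$. The set $\sing(A)$ consists of the points across
which $A$ does not extend smoothly in any gauge. For a connection $\beta$ on $S^4$ we
write $E(\beta)=\int_{S^4}|F_\beta|^2$, and we call $\pi^*\beta$, where
$\pi(x)=x/|x|$, the \emph{cone} over $\beta$.

The following theorem holds for all boundary data. Its interior part is known from
\cite{PR} and \cite{Y}.

\begin{theorem}\label{thmreg}
For every $\phi\in\mathcal A(P)$ the infimum \eqref{plateau} is attained. At each
point of the finite set $\sing(A)\subset B$, the rescalings of a minimizer $A$
converge smoothly, up to gauge, to the cone over a nonflat Yang--Mills connection on
$S^4$.
\end{theorem}

We call this connection on $S^4$ the \emph{link} of the singular point. Our main
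result identifies the links.

\begin{theorem}\label{mainthm}
There is an open dense set $\mathcal G\subset\mathcal A(P)$ such that for
$\phi\in\mathcal G$ the minimizer of \eqref{plateau} is unique, and all its links are
self-dual or anti-self-dual. In particular all links have $c_2\neq0$. The number of
singular points and their Chern numbers are locally constant on $\mathcal G$.
\end{theorem}

Thus for generic data topology is the only source of singularities:

\begin{corollary}\label{maincor}
Let $\phi\in\mathcal G$ and let $A$ be the minimizer. Then $\sing(A)$ is the support
of the distribution $d\tr(F_A\wedge F_A)$. If $P$ is trivial, then either $A$ is smooth
on $\bar B$, or the infimum of $\YM$ over the smooth extensions of $\phi$ is strictly
larger than $W(\phi)$.
\end{corollary}

\subsection{Constructing bundles with singularities by minimization}
Problem \eqref{plateau} belongs to a program whose aim is to let a variational
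problem choose both a connection and the singular bundle which carries it. The abelian
model was treated by Petrache \cite{P1}, who proved that $L^p$-minimal vector fields
with integer fluxes in $B^3$ have isolated interior singularities. That paper names
the $SU(2)$ problem in dimension $5$ as its goal, and stresses that the singularities
of the model should be understood through their nonzero degree.

Petrache and Rivi\`ere \cite{PR} then solved the nonabelian Plateau problem in a
space of weak connections, in which the connections with finitely many point defects
are dense, and proved that minimizers have isolated interior singularities. See also
Caniato--Rivi\`ere \cite{CR} for the $\epsilon$-regularity in that space. Tangent
cones are unique by Yang \cite{Y}; see also Caniato--Parise \cite{CP}. Petrache
\cite{P2} showed that the cone over the standard instanton is minimizing. These
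results do not say which links occur, nor whether a singularity must carry any
topology. To our knowledge Theorem \ref{mainthm} is the first generic regularity
result for Yang--Mills minimizers.

The difficulty is that $S^4$ carries many Yang--Mills connections which are not
instantons, also on the trivial bundle \cite{SSU,SS}. They are all unstable:

\begin{theorem}[Bourguignon--Lawson \cite{BL}]\label{thmBL}
An $SU(2)$ Yang--Mills connection on $S^4$ with nonnegative second variation is
self-dual or anti-self-dual.
\end{theorem}

This theorem cannot be applied directly to the link of a minimizer. Because of Hardy's
inequality, stability of the cone only bounds the Jacobi eigenvalues of the link from
below by $-1/4$. We show that a negative eigenvalue prevents the singularity from
surviving under perturbations of $\phi$.

\subsection{What remains open}
We do not prove that the Chern numbers in Theorem \ref{mainthm} are $\pm1$. Nor do we
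decide whether a link which is not an instanton can occur for some
$\phi\notin\mathcal G$.

\subsection{Relation to harmonic maps and outline of the paper}
Minimizing maps $B^3\to S^2$ have isolated singularities \cite{SU}, of degree $\pm1$
\cite{BCL}. There the fact that the degree is nonzero is automatic, because harmonic
maps $S^2\to S^2$ are holomorphic or antiholomorphic. Theorem \ref{mainthm} supplies
the corresponding fact in gauge theory, for generic data.

Removing singularities by perturbing the boundary goes back to Hardt and Simon
\cite{HS}, who used the maximum principle. We follow instead the strategy of Li--Wang
\cite{LW} and Carlotto--Li--Wang \cite{CLW} for minimal submanifolds: persistent
singularities produce slowly growing Jacobi fields, and a Fredholm index shows that
there are too few of these. The closest earlier result is by Xuanyu Li \cite{Li}, who
showed that for harmonic maps generic boundary data force the links of isolated
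singularities to have the least possible Morse index. See also \cite{GL}. Passing to
a smaller ball to gain uniqueness is a classical device, used for instance in
\cite{AL}.

For connections we have to fix a gauge uniformly down to the singular points, and we
need estimates up to the boundary. We therefore develop the regularity theory of
\eqref{plateau} directly. Section \ref{secext} contains the comparison constructions,
Section \ref{secereg} the $\epsilon$-regularity theorem, and Section \ref{seccomp} the
proof of Theorem \ref{thmreg}. In Section \ref{secjac} we study Jacobi fields, and in
Section \ref{secfinal} we prove Theorem \ref{mainthm}.

\section{Extensions of connections from the boundary}\label{secext}
We call a connection \emph{admissible} if it has finite energy and, away from finitely
many punctures, its local connection forms and its curvature are in $L^p_{loc}$ and its
transition functions are in $W^{1,p}_{loc}$, for all $p<\infty$. Punctures are allowed
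only at interior points of $5$-dimensional domains. This class is preserved by
bi-Lipschitz maps, by restriction to almost every slice, and by gluing along a
hypersurface on which the two pull-backs are identified.

An admissible bundle is isomorphic to a smooth one. Hence an admissible extension of
$\phi$ is approximated in energy by elements of $\mathcal R_\phi$: shrink it slightly,
fill the collar with $\pi^*\phi$, and mollify. We may therefore use admissible
competitors in \eqref{plateau}.

\subsection{Two gauges}
The averaging of radial gauges in the next lemma comes from \cite{TT}.

\begin{lemma}\label{gauges}
\begin{enumerate}
\item[(a)] If $A$ is locally Lipschitz away from a finite subset of $B_r\subset\R^5$,
there is a $W^{1,2}$-gauge $\tau$ with
$\int_{B_r}|A^\tau|^2\le Cr^2\int_{B_r}|F_A|^2$.
\item[(b)] Let $(n,p)=(4,2)$ or $(3,7/4)$. If $\beta$ is admissible on $S^n$ and
$\|F_\beta\|_{L^p}$ is small enough, there is a global trivialization in which
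$\|\beta\|_{L^4}\le C\|F_\beta\|_{L^p}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The radial gauge centered at $y$ is defined outside finitely many rays, which are
removable for $W^{1,2}$. It satisfies
$|A^\tau(x)|\le Cr\int_0^1|F_A|(y+t(x-y))\,dt$. Square this and average over
$x,y\in B_r$, integrating first in $x$ if $t\geq1/2$ and first in $y$ otherwise.

(b) Cover $S^n$ by two balls. On each of them Uhlenbeck's theorem \cite{U,We} gives a
gauge with $\|\beta\|_{L^4}\le C\|\beta\|_{W^{1,p}}\le C\|F_\beta\|_{L^p}$. On some
$(n-1)$-sphere in the overlap, the transition function $g$ has
$\|dg\|_{L^4}\le C\|F_\beta\|_{L^p}$. Since $4>n-1$, there we have $g=g_0\exp v$ with
$g_0$ constant and $v$ uniformly small. Extend $g$ to one side by cutting off $v$, and
glue the two gauges along this sphere.
\end{proof}

\subsection{Cones and small energy extensions}
Let $B^+=B\cap\{x_5>0\}$, and let $H$ and $D$ be the curved and flat parts of its
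boundary. Let $\Psi$ be a smooth $su(2)$-valued $1$-form on $\bar B$ with
$\|\Psi\|_{C^1}\le\eta\le1$, and let $\beta$ be a connection on $H$ whose pull-back to
the equator is identified with that of $\Psi$. We put $E(\beta)=\int_H|F_\beta|^2$, and
we denote by $W^+(\beta,\Psi)$ the infimum of the energy on $B^+$ among admissible
connections which pull back to $\beta$ on $H$ and to $\Psi$ on $D$. The displacement
of the vertex in (a) below is modeled on \cite{HL}.

\begin{lemma}\label{ext}
There are $C,\epsilon_1>0$ with the following properties.
\begin{enumerate}
\item[(a)] On the ball $W(\beta)\le E(\beta)$. On the half-ball, for $0<h<1/2$,
$$W^+(\beta,\Psi)\le\int_H(1-hx_5+Ch^2)|F_\beta|^2+C\eta^2/h.$$
\item[(b)] If $E(\beta)+\eta^2\le\epsilon_1$, then $W(\beta)\le0.35\,E(\beta)$ and
$W^+(\beta,\Psi)\le0.35\,E(\beta)+C\eta^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The cone $\pi^*\beta$ has energy $E(\beta)$ on $B$. On $B^+$ take the cone with
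vertex $v=he_5$ over the whole boundary. Let $\vartheta$ be the angle between $x-v$ and
the normal at the boundary point $x$. By conformal invariance in dimension $4$, the
energy of this cone is at most $\int_{\partial B^+}|x-v|\,|F|^2/\cos\vartheta$. On $H$
we have $\sin\vartheta\le h$ and $|x-v|\le1-hx_5+h^2$. On $D$ we have
$\cos\vartheta\ge h/2$.

(b) We treat the half-ball; for the ball take $\Psi=0$ and omit the reflections. Put
$\kappa=E(\beta)^{1/2}+\eta$. Extend $\beta$ by $\Psi$ to $S^4$ and apply Lemma
\ref{gauges}(b). On the lower hemisphere the new gauge differs from the old one by a
map $g$ with $\|dg\|_{L^4}\le C\kappa$. Extend $g$ by even reflection and apply
$g^{-1}$. Now $b=\beta-\Psi|_H$ pulls back to zero on the equator, and
\begin{equation}\label{best}
\|b\|_{L^4}\le C\kappa,\qquad\|db\|_{L^2}\le E(\beta)^{1/2}+C(\eta+\kappa^2).
\end{equation}
Extend $b$ by odd reflection and write $b=b_0+dv$, with $d^*b_0=0$, $v$ odd and
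$\|v\|_{W^{1,4}}\le C\kappa$. The first eigenvalue of the Hodge Laplacian on coclosed
$1$-forms of $S^4$ is $6$, so $\|b_0\|_{L^2}^2\le\|db\|_{L^2}^2/6$.

The gauge transformation $\exp(-v)$ is the identity on the equator. It replaces $b$ by
a form $b'$ which still satisfies \eqref{best}, and
$\|b'-b_0\|_{L^2}\le C\kappa^2$. We use the competitor $\Psi+|x|^2\pi^*b'$. Its
curvature differs from $d(|x|^2\pi^*b')$ by $O(\eta+\kappa^2)$ in $L^2$, and
$$\int_{B^+}|d(|x|^2\pi^*b')|^2=\tfrac45\|b'\|_{L^2}^2+\tfrac15\|db'\|_{L^2}^2
\le\tfrac13\big(E(\beta)^{1/2}+C(\eta+\kappa^2)\big)^2.$$
This gives the claim for $\epsilon_1$ small.
\end{proof}

\subsection{Concentrated curvature can be removed}
The next lemma plays the role of the Luckhaus lemma \cite{Lu}.

\begin{lemma}\label{cut}
Let $\Omega$ be bi-Lipschitz equivalent to $B$, and let $\beta_i$ be admissible
connections on $\partial\Omega$ with $\sup_i\|F_{\beta_i}\|_{L^2}<\infty$ and
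$\|F_{\beta_i}\|_{L^1}\to0$. Then a subsequence has admissible extensions to $\Omega$
whose energies tend to $0$.
\end{lemma}
\begin{proof}
We may assume that $\Omega$ is a cube. By Fatou's lemma there is a hyperplane,
orthogonal to an edge and meeting its middle third, such that on its intersection $Z$
with $\partial\Omega$ a subsequence of the curvatures is bounded in $L^2$ and tends to
$0$ in $L^1$. It then tends to $0$ in $L^{7/4}$. Since $Z$ is bi-Lipschitz equivalent
to $S^3$, Lemma \ref{gauges}(b) gives gauges with $\|\beta_i\|_{L^4(Z)}\to0$.

Extend $\beta_i|_Z$ to the $4$-dimensional cross-section by cutting it off in a collar
of width $w_i=\|\beta_i\|_{L^2(Z)}$. The energy of this extension is at most
$Cw_i+C\|\beta_i\|^2_{L^2(Z)}/w_i\to0$. We have cut $\Omega$ into two boxes whose
boundary connections again satisfy the hypotheses, and the total boundary energy has
increased by $o(1)$.

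Repeat this until all boxes have edges between $\delta/3$ and $\delta$. Fill each box
with the cone over its boundary. The total energy is at most
$C\delta(\|F_{\beta_i}\|_{L^2}^2+o(1))$. A diagonal argument with $\delta\to0$
concludes the proof.
\end{proof}

\section{The $\epsilon$-regularity theorem}\label{secereg}
We call $A_i\in\mathcal R_{\phi_i}$ a \emph{minimizing sequence} if $\phi_i\to\phi$
smoothly and $\YM(A_i)-W(\phi_i)\to0$. After passing to a subsequence, the measures
$|F_{A_i}|^2dx$ on $\bar B$ converge to a measure $\mu$. We extend $A_i$ by
$\pi^*\phi_i$ outside $B$; this extension is locally Lipschitz in a radial gauge.

The interior arguments below use only that no modification inside a ball lowers the
energy of $A_i$ by more than $o(1)$. This remains true after rescaling about points
$x_i$ by factors $r_i\to0$, provided $\YM(A_i)-W(\phi_i)=o(r_i)$. We call such
rescaled sequences \emph{blow-up sequences}. By a diagonal argument, all tangent
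measures of $\mu$, and their tangent measures, are limits of blow-up sequences.

\begin{theorem}[$\epsilon$-regularity]\label{ereg}
There are $\epsilon_0,c>0$, and $r_0>0$ depending on $\sup_i\|\phi_i\|_{C^2}$, with the
following property. Suppose that $x\in\bar B$, $r\le r_0$ and
$\mu(B_r(x))<\epsilon_0r$. Then along a subsequence, and in suitable measurable gauges,
$F_{A_i}$ converges weakly in $L^2(B_{cr}(x)\cap B)$ to the curvature of a Yang--Mills
connection $A$. This connection is smooth up to $\partial B$, has boundary value
$\phi$, and satisfies $|F_A|^2dx\le\mu$. In a suitable gauge its $C^k$-norms are bounded
in terms of $k$, $r$ and finitely many derivatives of $\phi$.

The limits on overlapping balls glue to a connection on a bundle. If the sequence is
constant, the limit is gauge equivalent to it.
\end{theorem}

\subsection{Monotonicity and decay}
\begin{lemma}\label{decay}
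The density $\Theta(x)=\lim_{r\to0}\mu(B_r(x))/r$ exists for all $x\in\bar B$, and the
ratio is nondecreasing as long as $B_r(x)\subset B$. Given $\epsilon>0$ we can choose
$\epsilon_0,r_0$ such that the hypothesis of Theorem \ref{ereg} implies
\begin{equation}\label{morrey}
\mu(B_\rho(y))\le\epsilon r(\rho/r)^{8/3}\qquad
\text{for }y\in B_{r/8}(x),\ \rho\le r/8.
\end{equation}
\end{lemma}
\begin{proof}
Let $m(r)=\mu(B_r(y))$ with $B_r(y)\subset B$, and let $\beta_i(r)$ be the rescaled
pull-back of $A_i$ to $\partial B_r(y)$. Fatou's lemma gives
$\liminf_iE(\beta_i(r))\le m'(r)$ for almost all $r$. By Lemma \ref{ext},
$$m\le rm',\qquad\text{and}\qquad m\le0.35\,rm'\ \text{ if }m'<\epsilon_1.$$
The first inequality shows that $m/r$ is nondecreasing. If $m/r\le0.35\,\epsilon_1$ at
one radius, then $m\le0.35\,rm'$ at almost all smaller radii, also when
$m'\geq\epsilon_1$. Hence $m/r^{8/3}$ is nondecreasing there.

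For $y\in\partial B$ flatten the boundary by a chart which is isometric at $y$, and
define $m$ with the half-balls of this chart. At scale $r$ energies change by a factor
$1+O(r)$. In the radial gauge centered at $y$, the rescaling of $\pi^*\phi_i$ is a form
$\Psi$ with $\|\Psi\|_{C^1}\le Cr^2$. Lemma \ref{ext}, with $h=r$, gives for small $r$
$$m\le(1+Cr)rm'+Cr^4,\qquad\text{and}\qquad
m\le0.36\,rm'+Cr^5\ \text{ if }m'<\epsilon_1/2.$$
So $e^{Cr}(m/r+Cr)$ is nondecreasing. As before, once $m/r$ is small the second
inequality holds at almost all smaller radii. Since $0.36\cdot8/3<1$, it gives
$(m/r^{8/3})'\geq-Cr^{4/3}$.

For a general center $y$ we use the boundary estimate, at the nearest boundary point,
down to the scale $\operatorname{dist}(y,\partial B)$, and the interior estimate below
that scale.
\end{proof}

\subsection{Proof of the $\epsilon$-regularity}
\begin{proof}[Proof of Theorem \ref{ereg}]
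After adjusting $c$ and rescaling, we work on a unit ball $B_1$ which either lies in
the domain or is centered on its boundary. By \eqref{morrey} we may assume that the
extended connections satisfy
$$\limsup_i\int_{B_\rho(y)}|F_{A_i}|^2\le\epsilon\rho^{8/3}
\quad\text{for all }B_\rho(y)\subset B_1,$$
with $\epsilon$ small. We identify $SU(2)$ with the unit quaternions and use the
associated bundle with fibre $\mathbb H$. Gauges are its unit sections, and for two
sections $s,s'$ the product $\bar ss'$ is a gauge invariant function.

\textbf{Step 1: harmonic sections.} Let $\tau_i$ be the gauge of Lemma
\ref{gauges}(a) on $B_1$. Let $s_i$ minimize $\int_{B_1}|\nabla_{A_i}s|^2$ among the
sections equal to $\tau_i$ on $\partial B_1$. By truncation $|s_i|\le1$.

Consider a ball $B_\rho(y)\subset B_1$ with its own gauge from Lemma \ref{gauges}(a),
and let $\omega$ be the $L^2$-norm of the connection form $A_i$ on that ball. In this
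gauge $s_i$ is a function $u$. Let $h$ be the harmonic function with the same boundary
values, and write $\nabla u=du+A_iu$. We have $\langle\nabla u,\nabla(u-h)\rangle=0$
and $\langle dh,d(u-h)\rangle=0$ in $L^2(B_\rho(y))$. Thus
$$\|\nabla u-dh\|^2=-\langle\nabla u,A_i(u-h)\rangle+\langle\nabla u-dh,A_iu\rangle.$$
Since $|u|,|h|\le1$, this yields
\begin{equation}\label{harm}
\|\nabla u-dh\|^2\le C\omega\|\nabla u\|+C\omega^2,\qquad
\omega^2\le C\rho^2\int_{B_\rho(y)}|F_{A_i}|^2.
\end{equation}
We draw two consequences.

First, let $n(\rho)=\limsup_i\int_{B_\rho(y)}|\nabla s_i|^2$. Since $|dh|^2$ is
subharmonic, $n(t\rho)\le Ct^5n(\rho)+C_t\epsilon\rho^{14/3}$ for $0<t<1$. Moreover
$\limsup_i\int_{B_1}|\nabla s_i|^2\le C\epsilon$ by comparison with $\tau_i$. By
iteration,
\begin{equation}\label{camp}
n(\rho)\le C\epsilon\rho^{14/3}\qquad\text{for }y\in B_{3/4},\ \rho\le1/8.
\end{equation}

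Second, cover $B_{3/4}$ by balls of radius $\rho/2$ whose doubles have bounded overlap.
The left sides of \eqref{harm} for the doubled balls add up to at most $C\rho$. On each
ball of the cover, the functions $u$ are precompact in $L^2$ and the forms $dh$ are
precompact in $C^0$ as $i$ varies. As $\rho$ is arbitrary, $\bar s_i\nabla s_i$ and
$|\nabla s_i|$ are precompact in $L^2(B_{3/4})$.

\textbf{Step 2: the limit connection.} Along a subsequence $|s_i|\to f$ in $L^2$. By
\eqref{camp} and Morrey's lemma, $f$ has a small H\"older seminorm. By the Kato and
Poincar\'e inequalities applied to $s_i-\tau_i$, we have
$\|1-f\|_{L^2}^2\le C\epsilon$. Hence $f\geq1/2$ on $B_{1/2}$.

Write $s_i=|s_i|\sigma_i$ with $\sigma_i$ a measurable unit section, and put
$\gamma_i=\bar\sigma_i\nabla s_i$. By Step 1, along a subsequence $\gamma_i$ converges
in measure and $|\gamma_i|$ converges in $L^2$. So $\gamma_i\to\gamma$ in
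$L^2(B_{1/2})$. We may also assume
$\bar\sigma_iF_{A_i}\sigma_i\rightharpoonup F$, and then $|F|^2dx\le\mu$ inside the
domain. We pass to the limit in the identities
$$\operatorname{Re}\gamma_i=d|s_i|,\qquad
d(|s_i|\gamma_i)=\bar\gamma_i\wedge\gamma_i+\bar s_iF_{A_i}s_i,\qquad
\dv\operatorname{Im}(|s_i|\gamma_i)=0.$$
The first gives $\gamma=df+fA$ for an imaginary $1$-form $A$. The other two become
\begin{equation}\label{hodge}
dA+A\wedge A=F,\qquad\dv(f^2A)=0.
\end{equation}

Let $\xi$ be an imaginary test $1$-form supported inside the domain, and put
$a_i=s_i\xi\bar s_i$. These forms are uniformly bounded, and in $L^2$
$$\bar\sigma_i(d_{A_i}a_i)\sigma_i
=|s_i|(\gamma_i\wedge\xi-\xi\wedge\bar\gamma_i)+|s_i|^2d\xi\ \longrightarrow\
d_A(f^2\xi).$$
Comparing $A_i$ with $A_i+ta_i$ we find $\int\langle F,d_A(f^2\xi)\rangle=0$. Since
$f^{-2}\in W^{1,2}\cap L^\infty$, it follows that $d_A^*F=0$ weakly.

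\textbf{Step 3: smoothness.} By \eqref{camp} and \eqref{hodge},
$\int_{B_\rho(y)}(|dA|+|d^*A|)\le C\epsilon^{1/2}\rho^{23/6}$. Adams' theorem \cite{Ad}
says that the Riesz potential of order one of a function with such Morrey growth in
$\R^5$ lies in weak $L^7$. Thus $A$ is small in $L^6(B_{1/4})$.

In the boundary case let $\Psi$ be $\pi^*\phi$ in a smooth gauge in which it is small.
Outside the domain we have $A=\Psi^g$, by the argument of Step 4 below, and then
$g\in W^{1,6}$. Extending $g$ by reflection and applying $g^{-1}$, we arrange that
$A=\Psi$ outside the domain. In the interior case put $\Psi=0$.

Since $6>5$, the implicit function theorem gives, on a smaller smooth domain, a gauge
transformation $\exp v$ with $v\in W^{1,6}_0$ after which $a=A-\Psi$ satisfies
$d^*a=0$. Moreover $da\in L^2$, and $a$ pulls back to zero on $\partial B$. So $a$ is
locally $W^{1,2}$ up to $\partial B$. It solves weakly, with these elliptic boundary
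conditions, a system
$$\Delta a=\nabla(A*A)+A*\nabla A+A*A*A+\text{smooth terms},$$
where $*$ denotes multilinear products. With $A\in L^6$ this system is subcritical, and
the usual $L^p$-bootstrap gives smoothness with estimates (compare \cite{Ma,We}).

\textbf{Step 4: gluing.} Let $s_i,s_i'$ be the sections on two overlapping balls. The
functions $\bar s_is_i'$ are bounded in $W^{1,2}$. So along a subsequence
$\bar\sigma_i\sigma_i'\to g$ almost everywhere, and these limits satisfy the cocycle
condition. Passing to the limit in
$d(\bar s_is_i')=\overline{\nabla s_i}\,s_i'+\bar s_i\nabla s_i'$ gives $dg=gA'-Ag$.
Hence $g$ is smooth in the gauges of Step 3. The same computation applies when $s_i'$
is a smooth frame of the exterior bundle, and it identifies the boundary value.
Finally, for a constant sequence $A$ is the given connection in the gauge $s/|s|$.
\end{proof}

\section{Compactness and the singular set}\label{seccomp}
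\subsection{Energy concentrates only at interior points}
\begin{proposition}\label{cones}
\begin{enumerate}
\item[(a)] If the limit $\mu$ of an interior blow-up sequence satisfies
$\mu(B_r)=\Theta_0r$ for all $r$, then its density vanishes on $\R^5\setminus\{0\}$.
\item[(b)] The limit $\mu$ of a minimizing sequence has density zero on $\partial B$.
\end{enumerate}
\end{proposition}
\begin{proof}
Both parts use the following observation. If the limit of a blow-up sequence is
concentrated on a Lebesgue null set, then $F_{A_i}\to0$ in $L^1_{loc}$. By Fatou's lemma
we can then apply Lemma \ref{cut} on almost every centered ball or half-ball, so the
limit measure is zero.

(a) Let $M$ be the limit of the nonnegative matrices
$\sum_k\langle F_{jk},F_{lk}\rangle\,dx$, so that $\tr M=2\mu$. Comparing $A_i$ with its
pull-backs under the flow of a test vector field $X$ gives the stationarity identity
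of \cite{Pr} for the limit:
\begin{equation}\label{stat}
\int\dv X\,d\mu=2\int\nabla X:dM.
\end{equation}
For $X=\psi(r)x$ it reads $\int(r\psi)'d\mu=2\int r\psi'\,dM(\partial_r,\partial_r)$.
The left side vanishes by hypothesis, so $M(\partial_r,\cdot)=0$ away from the origin.
Now $X=\psi(r)q(x/r)\partial_r$ gives $\int\psi'q\,d\mu=0$. Hence $\mu=dr\otimes\nu$ for
a finite measure $\nu$ on $S^4$. If $\nu$ had an atom at $p$, the tangent measure of
$\mu$ at $p$ would be a nonzero multiple of the length measure of a line. This
contradicts the observation. So $\nu$ has no atoms, which proves (a).

(b) Let $\mu'$ be a tangent measure at a boundary point of density $\Theta_0$. It lives
on $\{x_5\geq0\}$ and $\mu'(B_r)=\Theta_0r$. Apply Lemma \ref{ext}(a), with $h$ fixed
and $\eta\to0$, on the half-balls of radius $r\in(1,2)$. Dividing by $r$ and
integrating, we obtain
$$\Theta_0\le\int_{B_2\setminus B_1}\Big(1-h\frac{x_5}{|x|}+Ch^2\Big)d\mu'.$$
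Since $\mu'(B_2\setminus B_1)=\Theta_0$, letting $h\to0$ shows that on this annulus
$\mu'$ is concentrated on $\{x_5=0\}$. The same holds on every annulus, so
$\Theta_0=0$.
\end{proof}

\begin{proposition}\label{compact}
Let $A_i$ be a minimizing sequence. Then $\Sigma=\{\Theta>0\}$ is a finite subset of
$B$, and the local limits of Theorem \ref{ereg} define a minimizer
$A\in\mathcal R_\phi$ with $\mu=|F_A|^2dx$ and $\sing(A)=\Sigma$. If the $A_i$ are
minimizers, a subsequence converges to $A$, up to gauge, smoothly on compact subsets of
$\bar B\setminus\Sigma$.
\end{proposition}
\begin{proof}
By Lemma \ref{decay}, $\Sigma=\{\Theta\geq\epsilon_0\}$ and this set is closed. It lies
in $B$ by Proposition \ref{cones}(b). Suppose that $x_k\to x$ are distinct points of
$\Sigma$. By monotonicity, blowing up at $x$ with scales $|x_k-x|$ gives a measure with
positive density at a point of $S^4$, against Proposition \ref{cones}(a). So $\Sigma$ is
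finite, and Theorem \ref{ereg} yields $A\in\mathcal R_\phi$ with $|F_A|^2dx\le\mu$.

Adding a cut-off of $\pi^*(\phi_i-\phi)$ to a competitor for $\phi$ shows that
$\limsup W(\phi_i)\le W(\phi)$. Thus $\YM(A)\le\mu(\bar B)\le W(\phi)$. So $A$ is a
minimizer and $\mu=|F_A|^2dx$, and it cannot be smooth at a point of $\Sigma$.

If the $A_i$ are minimizers, then near each point of $\bar B\setminus\Sigma$ Theorem
\ref{ereg} applies to each $A_i$ with $i$ large, seen as a constant sequence. This
gives uniform $C^k$-bounds in local gauges, and smooth convergence follows by the
standard patching of gauges \cite{U,We}.
\end{proof}

In the situation of Proposition \ref{cones}(a), a blow-up sequence of minimizers
converges in the same way, smoothly on $\R^5\setminus\{0\}$. The limit has
$\iota_{\partial_r}F=0$, so it is the cone over a Yang--Mills connection $\Gamma$ with
$E(\Gamma)=\Theta_0$. From now on $\Theta(A,x)$ denotes the density of $|F_A|^2dx$.

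\subsection{Uniform convergence to the tangent cone}
We need a version of the uniqueness of tangent cones \cite{Si,Y} which is uniform along
sequences. We use the \L ojasiewicz--Simon inequality \cite{Y,FM}: if $\Gamma$ is a
Yang--Mills connection on $S^4$, there are $\theta\in(0,1/2]$ and $C$ such that
\begin{equation}\label{loj}
|E(\beta)-E(\Gamma)|^{1-\theta}\le C\|d_\beta^*F_\beta\|_{L^2}
\end{equation}
for all $\beta$ in a $C^3$-neighborhood of $\Gamma$.

\begin{proposition}\label{pinch}
Let $A_i\to A$ be minimizers as in Proposition \ref{compact}, and let
$x_i\to x\in\sing(A)$ with $\Theta(A_i,x_i)\to\Theta(A,x)$. Then for some $r_1>0$ and
all large $i$ we have $\sing(A_i)\cap B_{r_1}(x_i)=\{x_i\}$.

Write $A_i$ and $A$ in radial gauges about $x_i$ and $x$, as paths $\beta_i(t)$ and
$\beta(t)$ of connections on $S^4$, where $r=e^{-t}\le r_1$. Then $\beta(t)$ converges
smoothly to a Yang--Mills connection $\Gamma$ as $t\to\infty$. For suitable choices of
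these gauges, $\beta_i-\beta\to0$ with all derivatives, uniformly on
$S^4\times[-\log r_1,\infty)$.
\end{proposition}
\begin{proof}
Put $\Theta_0=\Theta(A,x)$. By monotonicity, for any $r_i\to0$ the limit of the blow-ups
of $A_i$ at $x_i$ with scales $r_i$ has constant density ratio $\Theta_0$. It is
therefore a smooth cone. Arguing by contradiction, we find $r_1$ such that for large
$i$ the connection $A_i$ is smooth on $B_{r_1}(x_i)\setminus\{x_i\}$, with
$|F_{A_i}|\le Cr^{-2}$. Elliptic estimates then give
$|\nabla^kF_{A_i}|\le C_kr^{-2-k}$.

Let $h(t)=e^t\int_{B_{e^{-t}}(x_i)}|F_{A_i}|^2-\Theta_0$. The identity \eqref{stat} and
the Yang--Mills equation give
$$h=E(\beta_i)-\|\beta_i'\|_{L^2}^2-\Theta_0,\qquad h'=-2\|\beta_i'\|_{L^2}^2,\qquad
\beta_i''-\beta_i'=d_{\beta_i}^*F_{\beta_i}.$$
Put $D(t)=h(t-1)-h(t+1)$. By dilation invariance, $-\beta_i'=\iota_{r\partial_r}F_{A_i}$
solves the linearized Yang--Mills equation, and it is $d_{A_i}^*$-closed. This is an
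elliptic system, so all covariant derivatives of $\beta_i'$ at time $t$ are bounded by
$C_kD(t)^{1/2}$.

Let $\Gamma$ be the link of some tangent cone of $A$ at $x$. Choose $t_0$ large with
$\beta(t_0)$ close to $\Gamma$. For large $i$ also $\beta_i(t_0)$ is close to $\Gamma$.
As long as $\beta_i(t)$ stays in the neighborhood where \eqref{loj} holds, we get
$|h(t)|\le CD(t)^{1/(2-2\theta)}$. The same bound holds for $|h(t\pm1)|$, because
$D\le1$ and $h$ is monotone. With $q(s)=\operatorname{sgn}(s)|s|^\theta$ this gives
$$q(h(t-1))-q(h(t+1))\geq\theta\max_\pm|h(t\pm1)|^{\theta-1}D(t)\geq C^{-1}D(t)^{1/2}.$$
Integrating from $t_0$ up to the exit time from the neighborhood, we find
\begin{equation}\label{length}
\int\|\beta_i'\|_{C^k}\,dt\le C_k\sup_{t\geq t_0-1}|h(t)|^\theta.
\end{equation}
The right side is as small as we like if first $t_0$ and then $i$ are large. Hence
$\beta_i$ never exits, and \eqref{length} holds on $[t_0,\infty)$. For the constant
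sequence this proves $\beta(t)\to\Gamma$. In general we combine \eqref{length}, and the
bounds on the derivatives of $\beta_i'$, with the smooth convergence on
$[-\log r_1,t_0]$, and then let $t_0\to\infty$.
\end{proof}

Propositions \ref{compact} and \ref{pinch} prove Theorem \ref{thmreg}.

\begin{corollary}\label{finite}
For each $\Lambda$, the densities $\Theta(A,x)\le\Lambda$ at singular points of
minimizers take only finitely many values.
\end{corollary}
\begin{proof}
Let $\Gamma_i$ be links whose energies converge. Rescale the corresponding minimizers at
scales so small that they approximate the cones over $\Gamma_i$ better and better. A
subsequence converges to a smooth cone, with link $\Gamma$. Thus $\Gamma_i\to\Gamma$ up
to gauge, and $E(\Gamma_i)=E(\Gamma)$ for large $i$ by \eqref{loj}.
\end{proof}

\section{Jacobi fields of a singular minimizer}\label{secjac}
In this section $A$ is a minimizer on a concentric ball $B'\supset\bar B$, and its
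singular set $\Sigma=\{x_1,\dots,x_N\}$ is contained in $B$. We denote the links by
$\Gamma_j$, the curvature by $F$, and the inclusion of $S^4$ by $i$. In local Coulomb
gauges $A$ is real analytic, as is every smooth Yang--Mills connection.

\begin{lemma}\label{unique}
$A|_B$ is the only minimizer with boundary value $i^*A$.
\end{lemma}
\begin{proof}
Let $A'$ be a minimizer with this boundary value. Gluing it to $A|_{B'\setminus B}$ gives
an admissible connection of least energy. It is weakly Yang--Mills across $S^4$, hence
smooth there by Step 3 of Theorem \ref{ereg}, hence analytic away from a finite set. It
agrees with $A$ on $B'\setminus\bar B$. Since a ball minus a finite set is simply
connected, this identification continues analytically by parallel transport.
\end{proof}

\subsection{Weighted spaces}
Fix a positive smooth function $\rho$ on $\overline{B'}\setminus\Sigma$ equal to
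$|x-x_j|$ near $x_j$. Let $H^k_w$ be the space of sections over $B$ with
$$\sum_{l\le k}\int_B\rho^{2(l-w)-5}|\nabla_A^la|^2<\infty,$$
and let $C^{k,\alpha}_w$ be the corresponding H\"older space of sections of size
$O(\rho^w)$.

Let $J$ be the Jacobi operator, i.e. the linearization of $d_A^*F_A$. It is formally
symmetric, and $Jd_A=0$, $d_A^*J=0$. We use two formally self-adjoint elliptic boundary
problems:
\begin{itemize}
\item $\Delta_A=d_A^*d_A$ on sections of the adjoint bundle, with $u=0$ on $S^4$;
\item $L=J+d_Ad_A^*$ on $1$-forms, with $i^*a=0$ and $d_A^*a=0$ on $S^4$.
\end{itemize}
By Proposition \ref{pinch} they differ from operators which are exactly conical near
$\Sigma$ by lower order terms which are compact between the weighted spaces.

Call $z\in\mathbb C$ a \emph{root} if, on one of the cones $\pi^*\Gamma_j$, the operator
has a nonzero solution whose components in an orthonormal radially parallel frame are
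homogeneous of degree $z$. We use the following standard facts \cite{LM,MP}. The real
parts of the roots form a discrete set. For $w$ outside it, the operator
$H^2_w\to H^0_{w-2}$ is Fredholm, with an elliptic estimate whose lower order term is
the $L^2$-norm on a compact subset of $\bar B\setminus\Sigma$. The index is locally
constant in $w$, and it drops strictly when $w$ increases past the real part of a root.
The same holds, with the same index, in the H\"older spaces. Finally, self-adjointness
gives
\begin{equation}\label{dual}
\operatorname{ind}_w=-\operatorname{ind}_{-3-w}.
\end{equation}

\begin{lemma}\label{scalar}
For $w\in[-3,0]$ the operator $\Delta_A$ is an isomorphism in the spaces of weight $w$.
\end{lemma}
\begin{proof}
The links have no nonzero parallel section of the adjoint bundle. Otherwise the
curvature would be that section times a harmonic $2$-form on $S^4$, and so would
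vanish. The roots solve $z(z+3)=\lambda$ with $\lambda$ an eigenvalue of some
$\Delta_{\Gamma_j}$. Since $\lambda>0$, they lie outside $[-3,0]$. By \eqref{dual} the
index is zero on this interval. The kernels are nested and the cokernels are nested in
the opposite order, so their dimensions are constant. For $w=-3/2$ the kernel is
trivial by integration by parts.
\end{proof}

Suppose that a link $\Gamma_j$ has a direction of negative second variation. Then its
Jacobi operator has an eigenform $b$ with $d_{\Gamma_j}^*b=0$ and eigenvalue
$\lambda<0$. On the cone, the form $r^\gamma\pi^*b$ solves $La=0$ if
$\gamma(\gamma+1)=\lambda$. One of these exponents has
$-1/2\le\operatorname{Re}\gamma<0$, so
\begin{equation}\label{root}
L\text{ has a root }z=\gamma-1\text{ with }-3/2\le\operatorname{Re}z<-1.
\end{equation}
From now on we fix $\delta\in(0,1/2)$ so small that $L$ has no root with real part in
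$[-1-\delta,-1)$, and we put $w=-1-\delta$.

\subsection{Moving the singular points}
Choose cut-off functions $\chi_j$ with disjoint supports in $B$, equal to $1$ near
$x_j$. Let $\X$ be the space of vector fields $\sum_j\chi_je_j$ with $e_j\in\R^5$. For
small $X\in\X$ let $g_X$ be the pull-back of the Euclidean metric by $\mathrm{id}+X$. It
is Euclidean outside a fixed compact subset $Z$ of $B\setminus\Sigma$. Consider
$$\mathcal E(X,a)=\tfrac12\int|F_{A+a}|^2_{g_X}\,d\mathrm{vol}_{g_X}.$$
This is half the Euclidean energy of the push-forward of $A+a$ by $\mathrm{id}+X$. Hence
$(0,0)$ minimizes $\mathcal E$ among small $X$ and $a\in C^\infty_c(B'\setminus\Sigma)$.
The Hessian at $(0,0)$ has the form
\begin{equation}\label{hess}
Q(X,a)=\int\big(|d_Aa|^2+2\langle F,a\wedge a\rangle+2\langle SX,a\rangle\big)
+\langle TX,X\rangle\geq0,
\end{equation}
where $T$ is symmetric on $\X$ and $SX$ is a smooth form supported in $Z$. Since
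$(\mathrm{id}+X)^*A$ is Yang--Mills for $g_X$, differentiation in $X$ gives
\begin{equation}\label{SX}
SX=-J(\iota_XF),\qquad\text{and so}\qquad d_A^*SX=0.
\end{equation}

\begin{definition}
A \emph{tame Jacobi field} is a pair $(X,a)\in\X\times H^2_w$ with
$$d_A^*a=0,\qquad Ja+SX=0,\qquad S^*a+TX=0.$$
Its boundary value is $i^*a$.
\end{definition}

The main result of this section is the following.

\begin{proposition}\label{jacobi}
\begin{enumerate}
\item[(a)] A tame Jacobi field with zero boundary value vanishes.
\item[(b)] If every smooth $1$-form on $S^4$ with values in the adjoint bundle is the
boundary value of a tame Jacobi field, then all links of $A$ have nonnegative second
variation.
\end{enumerate}
\end{proposition}

Both parts rely on unique continuation.

\begin{lemma}\label{uc}
Let $(Y,\xi)\in\X\times H^2_{-2+\delta}$ satisfy $d_A^*\xi=0$ and $J\xi+SY=0$. If
$i^*\xi=0$ and $\iota_{\partial_r}d_A\xi=0$ on $S^4$, then $(Y,\xi)=0$.
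\end{lemma}
\begin{proof}
\textbf{Step 1: the field is a gauge variation.} Extend $\zeta=\xi-\iota_YF$ by zero to
$B'$. By \eqref{SX} and the boundary conditions, $J\zeta=0$ weakly on
$B'\setminus\Sigma$. On a small ball solve $\Delta_Av=d_A^*\zeta$. Then
$\zeta'=\zeta-d_Av$ solves $L\zeta'=0$ and is analytic.

Suppose that $\zeta'=d_Au$ near some point of this ball. Extend $u$ by integrating this
equation along the rays from that point. The extension is analytic, so $\zeta'=d_Au$ on
the whole ball. Hence the set of points near which $\zeta$ is $d_A$-exact is open and
closed, and it contains $B'\setminus\bar B$. Local primitives differ by parallel
sections, so they can be continued along all paths. By simple connectivity
$\zeta=d_Au$ on $B'\setminus\Sigma$, with $u=0$ outside $B$.

\textbf{Step 2: $Y=0$.} Near $x_j$ we have $Y=e_j$, and
$d_A\iota_{e_j}F=\nabla_{e_j}F$ by the Bianchi identity. Thus
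$d_A\xi-\nabla_{e_j}F=[F,u]$. Pairing with $F$, and using interior estimates for $\xi$,
we get
$$\tfrac12\partial_{e_j}|F|^2=\langle F,d_A\xi\rangle=O(\rho^{-5+\delta}).$$
After blow-up, $|F_{\pi^*\Gamma_j}|^2$ is constant in the direction $e_j$. This function
is not identically zero and decays at infinity, so $e_j=0$.

\textbf{Step 3: $\xi=0$.} Now $\xi=d_Au$, so $\Delta_Au=0$. Radial integration gives
$u=O(\rho^{-1+\delta})$. Lemma \ref{scalar} implies $u=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jacobi}]
(a) Since $\delta<1/2$, both $d_Aa$ and $a/\rho$ are in $L^2$. Integration by parts
gives $Q(X,a)=0$. As $i^*a=0$, the extension of $a$ by zero is a limit of forms in
$C_c^\infty(B'\setminus\Sigma)$ for the norm $\|d_Aa\|_{L^2}+\|a/\rho\|_{L^2}$. The form
$Q$ is continuous for this norm, because $|F|\le C\rho^{-2}$. A null vector of the
nonnegative form \eqref{hess} lies in its kernel, so $Ja+SX=0$ holds weakly across
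$S^4$. This means that $\iota_{\partial_r}d_Aa=0$ on $S^4$, and Lemma \ref{uc} applies.

(b) Suppose that some link is unstable. By \eqref{root}, $L$ has a root with real part
between $-3-w=-2+\delta$ and $w$. Hence
$\operatorname{ind}_wL<\operatorname{ind}_{-3-w}L$, and \eqref{dual} gives
$\operatorname{ind}_wL<0$. The operator
$$\mathcal L(X,a)=(La+SX,\ S^*a+TX),\qquad
\mathcal L:\X\times H^2_w\to H^0_{w-2}\times\X,$$
with the boundary conditions of $L$, has the same index. So some $(\xi,Y)\neq0$, with
$\xi\in(H^0_{w-2})^*=H^0_{-2+\delta}$, annihilates its range. By elliptic regularity
$\xi$ lies in $H^2_{-2+\delta}$, is smooth up to $S^4$, satisfies the boundary
conditions, and $\mathcal L(Y,\xi)=0$.

Applying $d_A^*$ and using \eqref{SX} we find $\Delta_Ad_A^*\xi=0$. The section
$d_A^*\xi$ has weight $-3+\delta$ and vanishes on $S^4$, so it is zero by Lemma
\ref{scalar}.

Let $(X,a)$ be a tame Jacobi field with boundary value $\psi$. Since the weights of $a$
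and $\xi$ are dual, Green's formula has no contribution from $\Sigma$. It reads
$$0=\langle\mathcal L(X,a),(\xi,Y)\rangle-\langle(a,X),\mathcal L(Y,\xi)\rangle
=\int_{S^4}\langle\psi,\iota_{\partial_r}d_A\xi\rangle.$$
By hypothesis $\psi$ is arbitrary, so $\iota_{\partial_r}d_A\xi=0$ on $S^4$. Lemma
\ref{uc} gives $(Y,\xi)=0$, a contradiction.
\end{proof}

\section{The generic regularity result}\label{secfinal}
\subsection{Persistent singularities produce tame Jacobi fields}
Let $A_i\to A$ be minimizers. We say that the singularities \emph{persist} along this
sequence if for each $x\in\sing(A)$ and all large $i$ there are points $x_i\to x$ with
$\Theta(A_i,x_i)=\Theta(A,x)$. By Propositions \ref{compact} and \ref{pinch}, $A_i$ then
has no other singular points.

\begin{proposition}\label{lin}
Let $A$ be as in Section \ref{secjac} and put $\phi=i^*A$. Suppose that the
singularities persist along every sequence of minimizers on $B$ converging to $A$. Then
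all links of $A$ are self-dual or anti-self-dual, and for all boundary values near
$\phi$ the minimizer is unique.
\end{proposition}
\begin{proof}
\textbf{Step 1: a common gauge.} Let $A_i$ be minimizers with boundary values
$\phi_i\to\phi$. By Proposition \ref{compact} and Lemma \ref{unique} they converge to
$A$. Choose $X_i\in\X$, $X_i\to0$, such that $\mathrm{id}+X_i$ maps $\Sigma$ onto
$\sing(A_i)$. Use the gauges of Proposition \ref{compact} away from $\Sigma$ and
continue them by the radial gauges of Proposition \ref{pinch}. This gives
$$(\mathrm{id}+X_i)^*A_i=A+a_i,\qquad a_i\to0\text{ in }C^{2,\alpha}_{-1},\qquad
i^*a_i=\phi_i-\phi.$$

The map $(u,a)\mapsto d_A^*\big((A+a)^{\exp u}-A\big)$ is smooth from
$C^{3,\alpha}_0\times C^{2,\alpha}_{-1}$ to $C^{1,\alpha}_{-2}$, where the subscripts are
weights. Its derivative in $u$ at the origin is $\Delta_A$. By Lemma \ref{scalar} and
the implicit function theorem, a gauge transformation equal to the identity on $S^4$
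achieves in addition $d_A^*a_i=0$.

\textbf{Step 2: linearization.} Since $A_i$ is a minimizer, $(X_i,a_i)$ is a critical
point of $\mathcal E$ with respect to $X$ and to compactly supported variations of $a$.
Let $(X_i',a_i')$ and $\phi_i'$ come from a second such sequence, and put
$$\varepsilon_i=|X_i-X_i'|+\|a_i-a_i'\|_{H^2_w}+\|\phi_i-\phi_i'\|_{C^3}.$$
This is finite because $w<-1$. Suppose that $\varepsilon_i>0$, and let
$(Y_i,b_i)=(X_i-X_i',a_i-a_i')/\varepsilon_i$.

We subtract the Euler--Lagrange equations. Near $\Sigma$ their nonlinear terms have the
form $a*\nabla_Aa$ and $a*a*a$, and $a_i,a_i'\to0$ in $C^{2,\alpha}_{-1}$. The
dependence on $X$, and the equation $\partial_X\mathcal E=0$, involve only the compact
set $Z$. Therefore
$$\|Lb_i+SY_i\|_{H^0_{w-2}}+|S^*b_i+TY_i|\to0,\qquad d_A^*b_i=0.$$
A subsequence of $(Y_i,b_i)$ converges weakly to a tame Jacobi field $(Y,b)$.

We claim that $\|\phi_i-\phi_i'\|_{C^3}/\varepsilon_i$ does not tend to zero along this
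subsequence. Otherwise $i^*b=0$, so $(Y,b)=0$ by Proposition \ref{jacobi}(a). Then
$Y_i\to0$, and $b_i\to0$ in $L^2$ on compact subsets of $\bar B\setminus\Sigma$ by
Rellich's theorem. The elliptic estimate for $L$ gives $\|b_i\|_{H^2_w}\to0$. This
contradicts the normalization.

\textbf{Step 3: conclusion.} For $\phi_i=\phi_i'$ the claim shows that
$\varepsilon_i=0$ for large $i$, which proves uniqueness. Next take $A_i'=A$ and
$\phi_i=\phi+\psi/i$, with $\psi\ne0$ smooth. By the claim we obtain a tame Jacobi field
whose boundary value is a positive multiple of $\psi$. As $\psi$ is arbitrary,
Proposition \ref{jacobi}(b) and Theorem \ref{thmBL} apply.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}
Let $\mathcal U\subset\mathcal A(P)$ be open and nonempty. It suffices to find a
nonempty open subset of $\mathcal U$ on which the conclusions hold.

\textbf{Step 1: ordering the singular sets.} By Proposition \ref{compact} and
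monotonicity, after shrinking $\mathcal U$ the densities of all minimizers with data in
$\mathcal U$ are bounded. By Corollary \ref{finite}, their positive values belong to a
finite list $\theta_1>\dots>\theta_m$. Define the \emph{type} of a minimizer as
$(n_1,\dots,n_m)\in\mathbb N^m$, where $n_l$ is the number of its singular points of
density $\theta_l$. We order types lexicographically, which is a well-ordering.

Let $A_i\to A$ be minimizers with data in $\mathcal U$. For large $i$, every singular
point of $A_i$ is close to some $x\in\sing(A)$, and by monotonicity its density is at
most $\Theta(A,x)$. If equality holds, it is the only singular point of $A_i$ near $x$,
by Proposition \ref{pinch}. Suppose that for some $x$ equality holds at no nearby
point, and let $\theta_l$ be the largest density of such an $x$. Then $A_i$ and $A$ have
the same $n_1,\dots,n_{l-1}$, while $A_i$ has smaller $n_l$. We conclude that for large
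$i$ the type of $A_i$ is at most that of $A$. Moreover, if the type of $A$ is the least
among minimizers with data in $\mathcal U$, then the singularities persist.

\textbf{Step 2: minimizers of least type.} Let $A$ be any minimizer of least type with
data $\phi\in\mathcal U$. For $R<1$ close to $1$ restrict $A$ to $B_R$ and rescale to
$B$. Identify the boundary bundle with $P$ by radial parallel transport. We obtain a
minimizer $A_R$ with the same links, whose boundary value $\phi_R$ tends to $\phi$ as
$R\to1$, because $A$ is smooth up to $S^4$. Fix $R$ with $\phi_R\in\mathcal U$.

The connection $A_R$ is as in Section \ref{secjac}, and it has least type. By Step 1,
Proposition \ref{lin} applies to it. Hence the links of $A$ are self-dual or
anti-self-dual, and minimizers are unique for data near $\phi_R$.

\textbf{Step 3: an open set.} As the data tend to $\phi_R$, the minimizers converge to
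$A_R$ and the singularities persist. So for data in a neighborhood of $\phi_R$ the
minimizer is unique and has least type. By Step 2 its links are self-dual or
anti-self-dual. By Proposition \ref{pinch} they have the same Chern numbers as the
links of $A_R$. These numbers are nonzero, because a nonflat instanton $\Gamma$ has
$8\pi^2|c_2(\Gamma)|=E(\Gamma)>0$. \qed

\begin{proof}[Proof of Corollary \ref{maincor}]
The form $\tr(F_A\wedge F_A)$ is integrable, and it is closed away from $\sing(A)$. Its
integral over a small sphere about $x_j$ is $8\pi^2c_2(\Gamma_j)$. Hence
$$*\,d\tr(F_A\wedge F_A)=8\pi^2\sum_jc_2(\Gamma_j)\,\delta_{x_j},$$
and the first statement follows from Theorem \ref{mainthm}.

Suppose now that smooth extensions $A_i$ of $\phi$ satisfy $\YM(A_i)\to W(\phi)$. Their
limit is $A$, and $\mu=|F_A|^2dx$ by Proposition \ref{compact}. So the weak convergence
of curvatures in Theorem \ref{ereg} is strong, and
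$\tr(F_{A_i}\wedge F_{A_i})\to\tr(F_A\wedge F_A)$ in $L^1_{loc}(B\setminus\sing(A))$.
The forms on the left are closed in $B$. Pairing with $d\chi_j$, for $\chi_j$ a cut-off
function equal to $1$ near $x_j$, gives $c_2(\Gamma_j)=0$. Thus $\sing(A)$ is empty.
\end{proof}

\begin{thebibliography}{CLW}
\bibitem[Ad]{Ad} D. R. Adams, \emph{A note on Riesz potentials}, Duke Math. J. 42 (1975).
\bibitem[AL]{AL} F. Almgren, E. Lieb, \emph{Singularities of energy minimizing maps from
the ball to the sphere: examples, counterexamples, and bounds}, Ann. of Math. 128 (1988).
\bibitem[BL]{BL} J.-P. Bourguignon, H. B. Lawson, \emph{Stability and isolation phenomena
for Yang--Mills fields}, Comm. Math. Phys. 79 (1981).
\bibitem[BCL]{BCL} H. Brezis, J.-M. Coron, E. Lieb, \emph{Harmonic maps with defects},
Comm. Math. Phys. 107 (1986).
\bibitem[CP]{CP} R. Caniato, D. Parise, \emph{Almost minimizing Yang--Mills fields:
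log-epiperimetric inequality, non-concentration, and uniqueness of tangents},
arXiv:2410.15540.
\bibitem[CR]{CR} R. Caniato, T. Rivi\`ere, \emph{Coulomb gauges and regularity for
stationary weak Yang--Mills connections in supercritical dimension}, arXiv:2411.19910.
\bibitem[CLW]{CLW} A. Carlotto, Y. Li, Z. Wang, \emph{Non-persistence of strongly isolated
singularities, and geometric applications}, arXiv:2411.12677.
\bibitem[FM]{FM} P. Feehan, M. Maridakis, \emph{\L ojasiewicz--Simon gradient inequalities
for coupled Yang--Mills energy functionals}, Mem. Amer. Math. Soc. 267 (2020).
\bibitem[GL]{GL} D. Gutwein, T. Langlais, \emph{Deformations of harmonic maps with conical
singularities}, arXiv:2609.20588.
\bibitem[HL]{HL} R. Hardt, F.-H. Lin, \emph{Mappings minimizing the $L^p$ norm of the
gradient}, Comm. Pure Appl. Math. 40 (1987).
\bibitem[HS]{HS} R. Hardt, L. Simon, \emph{Area minimizing hypersurfaces with isolated
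singularities}, J. Reine Angew. Math. 362 (1985).
\bibitem[Li]{Li} X. Li, \emph{Isolated singularities of harmonic maps with generic boundary
data}, arXiv:2609.29994.
\bibitem[LW]{LW} Y. Li, Z. Wang, \emph{Minimal hypersurfaces for generic metrics in
dimension 8}, arXiv:2205.01047.
\bibitem[LM]{LM} R. Lockhart, R. McOwen, \emph{Elliptic differential operators on
noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem[Lu]{Lu} S. Luckhaus, \emph{Partial H\"older continuity for minima of certain
energies among maps into a Riemannian manifold}, Indiana Univ. Math. J. 37 (1988).
\bibitem[Ma]{Ma} A. Marini, \emph{Dirichlet and Neumann boundary value problems for
Yang--Mills connections}, Comm. Pure Appl. Math. 45 (1992).
\bibitem[MP]{MP} V. Maz'ya, B. Plamenevskii, \emph{Estimates in $L_p$ and in H\"older
classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value
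problems in domains with singular points on the boundary}, Math. Nachr. 81 (1978).
\bibitem[P1]{P1} M. Petrache, \emph{Interior partial regularity for minimal $L^p$-vector
fields with integer fluxes}, arXiv preprint, 2012.
\bibitem[P2]{P2} M. Petrache, \emph{A singular radial connection over $\mathbb B^5$
minimizing the Yang--Mills energy}, arXiv:1306.6763.
\bibitem[PR]{PR} M. Petrache, T. Rivi\`ere, \emph{The resolution of the Yang--Mills Plateau
problem in super-critical dimensions}, Adv. Math. 316 (2017), arXiv:1306.2010.
\bibitem[Pr]{Pr} P. Price, \emph{A monotonicity formula for Yang--Mills fields},
Manuscripta Math. 43 (1983).
\bibitem[SS]{SS} L. Sadun, J. Segert, \emph{Non-self-dual Yang--Mills connections with
quadrupole symmetry}, Comm. Math. Phys. 145 (1992).
\bibitem[SU]{SU} R. Schoen, K. Uhlenbeck, \emph{A regularity theory for harmonic maps},
J. Differential Geom. 17 (1982).
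\bibitem[SSU]{SSU} L. Sibner, R. Sibner, K. Uhlenbeck, \emph{Solutions to Yang--Mills
equations that are not self-dual}, Proc. Nat. Acad. Sci. USA 86 (1989).
\bibitem[Si]{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations,
with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem[TT]{TT} T. Tao, G. Tian, \emph{A singularity removal theorem for Yang--Mills
fields in higher dimensions}, J. Amer. Math. Soc. 17 (2004).
\bibitem[U]{U} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math.
Phys. 83 (1982).
\bibitem[We]{We} K. Wehrheim, \emph{Uhlenbeck compactness}, European Mathematical Society,
2004.
\bibitem[Y]{Y} B. Yang, \emph{The uniqueness of tangent cones for Yang--Mills connections
with isolated singularities}, Adv. Math. 180 (2003), arXiv:math/0203077.
\end{thebibliography}
\end{document}
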